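\documentclass{amsart}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Embeddings into spheres with finite smoothness]
{Strongly pseudoconvex hypersurfaces embed into spheres with any finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every smoothly bounded strongly pseudoconvex domain in $\C^n$ admits, for every finite $k$, a proper holomorphic embedding into a ball of $\C^N$ which is of class $\cC^k$ up to the boundary. One can take $N$ of the order of $k^{n-1}$ times any iterated logarithm of $k$, while for most real analytic hypersurfaces $N\ge ck^{n-1}$ is necessary even locally. In contrast, most real analytic Cauchy-Riemann manifolds have only trivial formal maps into real algebraic sets. This solves a problem of Forstneri\v c. It also shows that no fixed finite boundary smoothness forces a proper holomorphic map between balls to be rational.
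\end{abstract}

\maketitle

\section*{INTRODUCTION}

Let $M\subset\C^n$ be a generic Cauchy-Riemann (CR) submanifold of CR dimension $m\ge1$ and codimension $d\ge1$, so that $n=m+d$. An {\it algebraic model\/} for $M$ is a generic submanifold $M'\subset\C^N$ of codimension $d$ with polynomial defining functions. A CR map $M\to M'$ is {\it transverse\/} at a point if the complex linear extension of its differential is transverse to $M'$. The basic model for strongly pseudoconvex hypersurfaces is the unit sphere of $\C^N$.

Forstneri\v c [6] and Faran [5] proved that most real analytic strongly pseudoconvex hypersurfaces have no holomorphic embedding into a sphere. Forstneri\v c [8] then showed that the germs with a transverse holomorphic or formal embedding into some algebraic model form a set of the first category. Zaitsev [16] found explicit nonembeddable examples and answered a question from [8] on manifolds of higher codimension; see also Huang and Zaitsev [10]. Kossovskiy and Xiao [11] obtained algebraic differential equations for hypersurfaces which embed transversely into hyperquadrics. On the positive side, L\o w [13] and Forstneri\v c [6] embedded strongly pseudoconvex domains properly into balls. This method gives maps which are continuous up to the boundary. Lempert [12] used infinite dimensional spheres.

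Problem 2.4 of [8] asks what happens for CR embeddings of a given smoothness class, and in particular whether every real analytic strongly pseudoconvex hypersurface has a local $\cC^1$ CR embedding into an algebraic model, or into a sphere. To our knowledge this has remained open. We show that {\em every smooth strongly pseudoconvex hypersurface locally embeds into a sphere with any prescribed finite smoothness, and globally so if it bounds a bounded domain}. We determine the dimension required for smoothness $\cC^k$ up to an arbitrarily often iterated logarithm of $k$. We also remove from the theorem of [8] the hypotheses on the rank and transversality of the map, on the codimension and regularity of the target, and on the base point. Together these results decide, for most real analytic germs of any codimension and for each $k=1,2,\ldots,\infty$, whether there is a transverse $\cC^k$ embedding into an algebraic model (corollary 1.4).

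The negative results refine the dimension count of [6], [8]. The embeddings are built by adding small oscillating terms which are almost orthogonal to the map already constructed, as in Nash [14] and in [6], [13]. The colouring of nets and the reuse of target coordinates at distant scales come from Assouad [1], and lemma 2.2 uses D'Angelo's tensor product operation [3]. What is new is that orthogonality is achieved to high order by holomorphic row operations, with terms added at earlier scales as pivots.

\section{The main results}

We use the notation of [8]. For $t>0$ let $\mathcal R^t$ be the Banach space of $\R^d$-valued power series $r=\sum c_\alpha s^\alpha$ in $s=(x,y,u)\in\R^{2m+d}$, without constant and linear terms, such that $\sum|c_\alpha|t^{|\alpha|}<\infty$. Each $r\in\mathcal R^t$ defines the CR manifold
$$
 M_r=\{(x+iy,u+iv)\in\C^m\times\C^d\colon v=r(s),\ \max|s_j|<t\}.
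$$

\begin{definition}
A series $r\in\mathcal R^t$ is {\it general\/} if the components of its coefficients $c_\alpha$, $|\alpha|\ge2$, are algebraically independent over $\Q$.
\end{definition}

A nonzero rational polynomial in the coefficients has a closed nowhere dense zero set, and there are countably many such polynomials. Hence all series outside a set of the first category are general. We write $\log^{[\ell]}$ for the $\ell$-fold iterate of the function $k\mapsto\log(2+k)$.

\begin{theorem}
For $n\ge2$ and $\ell\ge1$ there is a constant $C=C(n,\ell)$ with the following property. Let $D\subset\C^n$ be a bounded strongly pseudoconvex domain with $\cC^\infty$ boundary $M$, and let $k\ge1$. Then $D$ has a proper holomorphic embedding into the unit ball of $\C^N$, where
$$
 N\le C\,k^{n-1}\log^{[\ell]}k, \eqno(1)
$$
which extends to a $\cC^k$ embedding of $\overline D$. Moreover, for every $a\in\cC^\infty(M)$ with $\frac12\le a\le1$ there is a map $G\in\cC^k(\overline D,\C^N)$, holomorphic in $D$, such that $|G|^2=a$ on $M$.
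\end{theorem}

\begin{theorem}
Let $r\in\mathcal R^t$ be general.

{\rm(a)} Let $X\subset\C^N$ be any real algebraic set, and let $F$ be a formal holomorphic map, at any point of $M_r$, which sends $M_r$ into $X$. Then $F$ sends the whole germ of $\C^n$ into a complex algebraic variety contained in $X$. If $X$ contains no complex curve, every $\cC^\infty$ CR map of a connected open subset of $M_r$ into $X$ is constant.

{\rm(b)} If a connected open subset of $M_r$ has a nonconstant $\cC^k$ CR map into the unit sphere of $\C^N$, then $N\ge ck^m$, where $c=c(m,d)>0$.
\end{theorem}

A map as in (a) is never transverse to an algebraic model, so (a) contains the theorem of [8] for $\mathcal R^t$. For $d=1$, part (b) shows that the exponent $n-1$ in (1) cannot be lowered. Let $\mathcal L=(\partial^2r/\partial z_j\partial\bar z_l)(0)$, where $z=x+iy$, denote the $\R^d$-valued Levi form of $M_r$ at $0$.

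\begin{corollary}
Let $r\in\mathcal R^t$ be general and $1\le k\le\infty$. The germ $(M_r,0)$ has a transverse $\cC^k$ CR embedding into an algebraic model if and only if $k<\infty$ and $\xi\cdot\mathcal L$ is positive definite for some $\xi\in\R^d$. In that case the model can be taken to be a product of $d$ spheres.
\end{corollary}

\begin{corollary}
For all $n\ge2$ and $k\ge1$ there is a nonrational proper holomorphic embedding of the ball of $\C^n$ into the ball of $\C^N$, with $N$ as in {\rm(1)}, which is of class $\cC^k$ up to the boundary.
\end{corollary}

Theorem 1.2 is proved in section 2. Here we prove the other statements.

\begin{proof}[Proof of theorem 1.3]
Write $Z$ for the coordinates of $\C^n$. If $f$ is a CR function of class $\cC^k$, the identity $df=\sum\partial_jf\,dZ_j$ on $M_r$ defines its holomorphic derivatives, and by iteration those of order $\le k$. Thus an expression $H=\sum_{j=1}^Nf_j\bar g_j$ has derivatives in $Z,\bar Z$ along $M_r$ in both cases of the following lemma.

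\begin{lemma}
Let $k\ge2$, and let $f_j,g_j$ be either formal holomorphic series at a point of $M_r$, or $\cC^k$ CR functions on an open subset of $M_r$. If $H$ vanishes identically on $M_r$ but one of its first derivatives does not, then
$$
 \binom{k+2m+d}{k}\le 2N\binom{k+n}{k}+d(2m+d)+1. \eqno(2)
$$
\end{lemma}

\begin{proof}
Differentiation of $H=0$ along $M_r$ gives $H_{s_l}+\sum_jH_{v_j}\,\partial r_j/\partial s_l=0$. So some $H_{v_j}$, say $H_{v_1}$, does not vanish identically on $M_r$. No nonzero polynomial over $\Q(i)$ in the functions $\partial^\alpha r_j$, $|\alpha|\ge2$, vanishes at $s=0$. By analyticity none vanishes to infinite order at any point. In the formal case we work in the fraction field of the formal series on $M_r$. In the other case we work in $\C$, and evaluate at a point, given by Baire's theorem, where $H_{v_1}$ and all these polynomials are nonzero. In both cases $H_{v_1}$ is invertible and the $\partial^\alpha r_j$, $|\alpha|\ge2$, are algebraically independent.

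Further differentiation expresses each $\partial^\alpha r_1$, $1\le|\alpha|\le k$, rationally over $\Q(i)$ through the derivatives of order $\le k$ of the $f_j,\bar g_j$ and the derivatives of orders $1,\ldots,k$ of $r_2,\ldots,r_d$. If $Q$ denotes the left side of (2), comparison of transcendence degrees gives
$$
 d(Q-1-2m-d)\le 2N\binom{k+n}{k}+(d-1)(Q-1),
$$
which is (2).
\end{proof}

For large $k$, (2) implies $N\ge ck^m$. To prove (b) we may assume that $k$ is large. Put $H=|F|^2-1$. If some first derivative of $H$ is not identically zero on $M_r$, apply the lemma to $H$. Otherwise apply it, with $k-1$ in place of $k$, to $\partial_jH$, choosing $j$ so that $\bar\partial_j\partial_jH=|\partial_jF|^2\not\equiv0$.

For (a) let $P$ be a real polynomial vanishing on $X$. The series $H=P(F,\bar F)$ and all its derivatives are finite sums of products $f\bar g$. If $H\ne0$, consider a derivative of least order which does not vanish identically on $M_r$. The lemma applies to a derivative of order one less, for every $k$, which is absurd. Hence $P(F,\bar F)=0$. Let $I\subset\C[W_1,\ldots,W_N]$ be the prime ideal of polynomials annihilating $F$. The tensor product of $\C[W]/I$ with its conjugate injects into the formal series in $Z,\bar Z$. So $P$ belongs to the ideal generated by $I$ and $\bar I$, and the variety of $I$ lies in $X$. If $X$ contains no complex curve, this variety is a point. Applying this to the Taylor series of a smooth CR map at every point gives the last assertion.
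\end{proof}

\begin{proof}[Proof of corollary 1.4]
Theorem 1.3(a) excludes $k=\infty$. Let $k<\infty$, and suppose that some $\xi\cdot\mathcal L$ is positive definite. This then holds for all vectors of some basis $\xi^1,\ldots,\xi^d$. For large $A$ the functions $\varrho_j=\xi^j\cdot(r-v)+A|r-v|^2$ are strongly plurisubharmonic near $0$, and they vanish on $M_r$. Near $0$ the set $\{\varrho_j<0\}$ agrees with a smoothly bounded strongly pseudoconvex domain. Let $F_j$ be its embedding from theorem 1.2. By Hopf's lemma $d|F_j|^2(0)$ is a positive multiple of $d\varrho_j(0)$. So $(F_1,\ldots,F_d)$ embeds $(M_r,0)$ transversely into a product of spheres.

Suppose that no $\xi\cdot\mathcal L$ is positive definite. The forms $\mathcal L$ with this property for which some $\xi\cdot\mathcal L$, $\xi\ne0$, is positive semidefinite make up a semialgebraic set defined over $\Q$. It has empty interior, as one sees by adding a small positive multiple of $\xi|z|^2$. It therefore lies in a hypersurface defined over $\Q$. Since $r$ is general, every $\xi\cdot\mathcal L$, $\xi\ne0$, has a negative eigenvalue, and the values of $\mathcal L$ have convex hull $\R^d$. Under this condition every $\cC^1$ CR function near $0$ extends holomorphically to a neighborhood of $0$, by Boggess and Polking [2]. Theorem 1.3(a) applies again.
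\end{proof}

\begin{proof}[Proof of corollary 1.5]
Let $f=c\,(Z,e^{Z_1})$ with a small $c>0$. Apply theorem 1.2 to $a=1-|f|^2$ on the sphere, and take $(f,G)$.
\end{proof}

\section{Proof of the embedding theorem}

It suffices to construct $G$. Indeed, for $a=1-|cZ|^2$ with a small $c>0$, the map $(cZ,G)$ is the required embedding by the maximum principle.

In this section $m=n-1$, the letters $x,y$ denote points of $M$, and $r,\rho$ denote scales. We use an integer $S\ge2n+1$ and a ratio of scales $\Lambda\ge16$, both chosen later, and put $\mu=(\ell+2)S$. The letter $C$ denotes constants depending only on $n$ and $\ell$, and $K$ denotes numbers of the form $C^S$. Both may change from line to line, and {\em the base of $K$ never depends on the choice of $\Lambda$}. All scales are at most $r_*$, which is chosen last and may depend on all the data. The symbol $o(1)$ refers to $r_*\to0$. The {\it size\/} of a polynomial is the sum of the moduli of its coefficients.

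\subsection*{Coordinates}
Let $\Sigma=\{\Im w=|z|^2\}\subset\C^m\times\C$, with coordinates $t=(\Re z,\Im z,\Re w)$. We give $z$ weight $1$ and $w$ weight $2$. A {\it motion\/} is a map
$$
 (z,w)\mapsto(z_0+Uz,\ w_0+w+2i\langle Uz,z_0\rangle),
 \qquad (z_0,w_0)\in\Sigma,\quad U\ \text{unitary}.
$$
Motions preserve $\Sigma$, the measure $dt$, and the Kor\'anyi metric, in which the distance from $0$ is $|w|^{1/2}$.

We recall the standard construction of support functions (cf.\ [15]). Let $\varrho$ be a strongly plurisubharmonic defining function of $D$. For $x\in M$ write
$$
 \varrho(Z)=-\Im\omega_x(Z)+L_x(Z-x)+O(|Z-x|^3),
$$
where $\omega_x$ is a holomorphic quadratic polynomial vanishing at $x$, and $L_x$ is the complex Hessian. Let $\tilde z_x(Z)\in\C^m$ be the $L_x$-orthogonal projection of $Z-x$ to $T^\C_xM$, written in an $L_x$-orthonormal basis. Near $x$ in $\overline D$ we have $|\tilde z_x|^2\le L_x(Z-x)\le\frac32\Im\omega_x$. Let $\psi_x$ be a cutoff function of small fixed radius, equal to $1$ near $x$. Solve $\bar\partial u_x=\omega_x^{-1}\bar\partial\psi_x$ on a fixed pseudoconvex neighborhood of $\overline D$, with uniform bounds on a smaller one. Put
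$$
 w_x=(\psi_x/\omega_x-u_x-iA)^{-1},\qquad z_x=\tilde z_x/(1-iA'w_x),
$$
with first $A$ and then $A'$ large. These functions are holomorphic and uniformly bounded on a fixed neighborhood of $\overline D$, and $w_x=\omega_x+O(\omega_x^2)$ near $x$. On $\overline D$ they satisfy
$$
 \Im w_x\ge0,\qquad |z_x|^2\le2|w_x|,\qquad |w_x|\ge c_D|Z-x|^2
$$
with $c_D>0$. They are local coordinates at $x$, uniformly in $x$, in which $M$ has the equation $\Im w=|z|^2$ up to terms of weight $\ge3$. Set
$$
 Z_{x,r}=(z_x/r,\,w_x/r^2),\qquad d(x,y)=|w_x(y)|^{1/2},\qquad
 \langle y\rangle_{x,r}=1+d(x,y)/r .
$$
The map $t_{x,r}=t\circ Z_{x,r}$ is defined on all of $M$ and is a chart near $x$.

\smallskip
{\em Scaling property}: As $r\to0$, the hypersurface $M$ in the coordinates $Z_{x,r}$ tends to $\Sigma$. If $d(x,y)/r$ stays bounded, the maps $Z_{x,r}\circ Z_{y,r}^{-1}$ approach a compact set of motions. The convergence is in $\cC^\infty$ on compact sets, uniformly in $x,y$.
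\smallskip

The first assertion is clear. For the second, note that $|x-y|=O(r)$ and $dw_x(y)-dw_y(y)=O(r)$. By Taylor's formula the maps subconverge to maps $(z_0+Uz,\,w_0+w+Q(z))$ with $U$ linear and $Q$ a holomorphic polynomial, $Q(0)=0$. Such a map sends $\Sigma$ into $\Sigma$ only if it is a motion.

It follows that at small distances $d$ is symmetric and satisfies the triangle inequality, up to factors close to $1$. Let $X_r\subset M$ be a maximal set with $d(x,x')\ge r$ for all distinct $x,x'\in X_r$. Every $y$ satisfies $d(x,y)\le2r$ for some $x\in X_r$. By comparison of volumes, at most $C\lambda^{2n}$ points $x\in X_r$ satisfy $d(x,y)\le\lambda r$, as long as $\lambda\ge1$ and $\lambda r$ is below a threshold independent of $r$. In total there are $O(r^{-2n})$ points. Hence, for small $r_*$,
$$
 \sum_{x\in X_r}\langle y\rangle_{x,r}^{-2n-1}\le C\qquad(y\in M). \eqno(3)
$$

\subsection*{Norms}
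For a smooth scalar, vector or matrix function $f$ on $M$ put
\begin{gather*}
 |f|_{y,r}=\sum_{|\alpha|\le S}\frac1{\alpha!}\,\bigl|\partial^\alpha(f\circ t_{y,r}^{-1})(0)\bigr|,\\
 \|f\|_r=\sup_y|f|_{y,r},\qquad
 \|f\|_{x,r,\lambda}=\sup_y\,\langle y\rangle_{x,r}^{-\lambda}|f|_{y,r}.
\end{gather*}
The seminorm $|f|_{y,r}$ is submultiplicative and increases with $r$. The exponents $\lambda$ add in products. If $d(x,y)\le Cr$, computing $|f|_{y,r}$ at $y$ in the chart $t_{x,r}$ changes it by at most a factor $K$, by the scaling property. We say that $f$ {\it vanishes to weight $j$} at $x$ if its Taylor series in $t_{x,r}$ has no terms of weight $<j$. Let $\tau(z,w)=i/(i+w)$.

\begin{lemma}
{\rm(a)} A polynomial $P$ in $Z_{x,r},\bar Z_{x,r}$ of weighted degree $\le j$ and size $\le1$ satisfies $\|P\|_{x,r,j}\le C^j$. Also $\|\tau(Z_{x,r})^j\|_{x,r,-2j}\le C^{j+S}$.

{\rm(b)} If $f$ vanishes to weight $j$ at $x$, where $j\le S\le\lambda$, then for $r\le\rho$
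$$
 \|f\|_{x,r,\lambda}\le C^\lambda(r/\rho)^j\|f\|_{x,\rho,\lambda}.
$$
\end{lemma}

\begin{proof}
Fix $y$ and put $\sigma=r+d(x,y)=r\langle y\rangle_{x,r}$.

(a) We have $|z_x|_{y,r}\le C\sigma$ and $|w_x|_{y,r}\le C\sigma^2$. For $\sigma$ below a threshold independent of $r$, this is the scaling property at scale $\sigma$. Above the threshold the values at $y$ satisfy these bounds and the other terms are $o(1)$. This proves the first claim. For $W=w_x/r^2$ we have $|i+W(y)|\ge\langle y\rangle_{x,r}^2/C$. So $i+W=(i+W(y))(1+\theta)$ with $\theta(y)=0$ and $|\theta|_{y,r}\le C$. The binomial series of $(1+\theta)^{-j}$ up to order $S$ gives the second claim.

(b) Assume $\|f\|_{x,\rho,\lambda}=1$. If $\sigma\ge\rho$, then $|f|_{y,r}\le|f|_{y,\rho}\le(2\sigma/\rho)^\lambda$, which suffices. Let $\sigma<\rho$. In the chart $t_{x,\rho}$ the functions $\partial^\alpha f/\alpha!$, $|\alpha|\le S$, are bounded by $C^\lambda$ on the cube $[-2,2]^{2n-1}$. On passing to the chart $t_{x,\sigma}$, the derivatives of order $S$ and the nonzero Taylor coefficients at $0$ are multiplied by at most $(\sigma/\rho)^j$. By Taylor's formula all $\partial^\alpha f/\alpha!$, $|\alpha|\le S$, are bounded by $C^\lambda(\sigma/\rho)^j$ on the cube of the new chart. This cube contains $y$. Hence $|f|_{y,r}\le|f|_{y,\sigma}\le C^\lambda(\sigma/\rho)^j$.
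\end{proof}

Given $x$, write $f=f_{(0)}+\cdots+f_{(S)}$. Here $f_{(j)}$, for $j<S$, is the part of weight $j$ of the Taylor series at $x$, regarded as a function on $M$, and $f_{(S)}$ is the remainder. By lemma 2.1,
$$
 \|f_{(j)}\|_{x,r,S}\le K(r/\rho)^j\|f\|_\rho \eqno(4)
$$
for all scales $r,\rho$ if $j<S$, and for $r\le\rho$ if $j=S$.

\subsection*{Sums of squares}
Call a function on the sphere $\{|Y|=1\}\subset\C^n$ a {\it sum of squares of degree $j$} if it equals $|\Phi|^2$ for a holomorphic polynomial map $\Phi$ of degree $\le j$.

\begin{lemma}
{\rm(a)} If $\eta(Y,\bar Y)$ is a real polynomial of degree $\le j$ and size $\le c$, then $c+\eta$ is a sum of squares of degree $j$.

{\rm(b)} A sum of squares of degree $j$ can be represented by a map $\Phi$ of degree $\le j$ with at most $\binom{j+m}{m}$ components.
\end{lemma}

\begin{proof}
On the sphere $1-|Y^\alpha|^2=|Y|^{2|\alpha|}-|Y^\alpha|^2$ is a sum of squares. So (a) follows from the identity
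$$
 2+2\Re(e^{i\theta}Y^\alpha\bar Y^\gamma)
 =|e^{i\theta}Y^\alpha+Y^\gamma|^2+(1-|Y^\alpha|^2)+(1-|Y^\gamma|^2).
$$
For (b), the positive semidefinite Hermitian forms in the monomials of degree $\le j$ which represent the given function make up a compact set, since monomials are orthogonal on the sphere. Choose one which maximizes $\sum_l l\int|\Phi_l|^2$, where $\Phi_l$ is the homogeneous part of degree $l$ and the integral is over the sphere. Take $\Phi$ with linearly independent components. If there were more than $\binom{j+m}{m}$ of them, then after a unitary change one component $h\ne0$ would have degree $<j$. Replacing it by $Y_1h,\ldots,Y_nh$ would increase the maximized quantity by $\int|h|^2$.
\end{proof}

We identify $\Sigma$ with the sphere minus a point by the Cayley map $Y=(2\tau z,\,2\tau-1)$. The polynomials of degree $\le j$ in $Y$ are exactly the products of $\tau^j$ with polynomials of degree $\le j$ in $(z,w)$. Lemma 2.1(a) gives $\|Y^\alpha(Z_{x,r})\|_r\le C^{S+|\alpha|}$.

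\subsection*{One scale}
The next lemma solves the equation $|g|^2=b$ approximately, with $O(S^m)$ functions. Property (iii) allows $g$ to serve later as a pivot.

\begin{lemma}
There are $\epsilon=C^{-S}<1$, $K_0=C^S$, $\Lambda_0=C$ and an integer $L\le CS^m$ such that the following holds for $\Lambda\ge\Lambda_0$ and $\rho=\Lambda^{1/2}r$. Let $b\in\cC^\infty(M)$ be real. Assume that for every $x\in M$ there is $c_x\in[\frac14,1]$ with
$$
 \|b_{(S)}\|_{x,\rho,S}\le\epsilon,\qquad
 |b-c_x|\le2^{S+1}\epsilon\ \text{ on the unit cube of the chart }t_{x,\rho}. \eqno(5)
$$
Then there are maps $g_x$ $(x\in X_r)$ into $\C^L$, holomorphic near $\overline D$, which together with $g=\sum g_x$ satisfy:

{\rm(i)} $\|g_x\|_{x,r,-2\mu}\le K_0$ and $\|g\|_r\le K_0$.

{\rm(ii)} $\bigl||g|^2-b\bigr|\le\epsilon/2$ on $M$.

{\rm(iii)} Let $y\in M$, and let $\Psi\colon M\to\C^L$ be smooth with $|\Psi-\bar g|_{y,r}\le1/K_0$. For every $f\in\cC^\infty(M)$ there is a row $B$ of holomorphic polynomials in $Z_{y,r}$, of weighted degree $<S$ and size $\le K_0|f|_{y,r}$, such that $f-B\Psi$ vanishes to weight $S$ at $y$.
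\end{lemma}

\begin{proof}
We choose first $\epsilon$, then a large constant $R$, and then $\Lambda_0$. The numbers $K$ in this proof do not depend on $R$.

{\em Approximation of $b$.} Fix $x\in X_r$. By (5), the polynomial $b-b_{(S)}-c_x$ in $t=t_{x,\rho}$ is bounded by $K\epsilon$ on the unit cube. Its degree is $<S$, so its size is at most $K\epsilon$. Near $0\in\Sigma$ the coordinates $t$ are analytic functions of $\Re Y_1,\ldots,\Re Y_m,\Im Y_1,\ldots,\Im Y_n$. Substituting and truncating, we get a real polynomial $\eta(Y,\bar Y)$ of degree $<S$ and size $\le K\epsilon$ which differs from the former by at most $K|t|^S$ for $|t|\le1/C$. So far $K$ is independent of $\epsilon$. Fix $\epsilon=C^{-S}$ so that the size of $\eta$ is at most $\frac14$.

Let $\tilde b_x$ and $\tilde\tau$ be the compositions of $c_x+\eta$ and $\tau$ with the dilation $(z,w)\mapsto(\Lambda^{-1/2}z,\Lambda^{-1}w)$. Then $0\le\tilde b_x\le2$ and $|\tau|\le|\tilde\tau|$ on $\Sigma$. By lemma 2.2(a) and the description of polynomials in $Y$, the function $|\tau/\tilde\tau|^{2S}\tilde b_x$ is a sum of squares of degree $S$. For $d(x,y)<Rr$ let $y_x\in\Sigma$ be the point with coordinates $t_{x,r}(y)$. Applying lemma 2.1(b) to $b_{(S)}$, we get for $\Lambda\ge CR^2$
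$$
 |\tilde b_x(y_x)-b(y)|\le K(R\Lambda^{-1/2})^S. \eqno(6)
$$

{\em A partition of unity.} Divide $M$ into Borel sets, one for each $x\in X_r$, contained in $\{d(x,\cdot)\le2r\}$. Let $V_x\subset\Sigma$ correspond to the set of $x$ under $t_{x,r}$. For $\zeta\in\Sigma$ let $\tau_\zeta$ be $\tau$ composed with the motion with $U=I$ which takes $\zeta$ to $0$. Define on $\Sigma$
$$
 \chi_x=\frac1{I_0}\int_{V_x}|\tau_\zeta|^{2(\mu+S)}\,d\zeta,\qquad
 I_0=\int_\Sigma|\tau|^{2(\mu+S)}\,dt\ge1/K.
$$
Fix $y\in M$. Transfer the sets $V_x$ with $d(x,y)<Rr$ to the chart $t_{y,r}$. They are disjoint there and cover the Kor\'anyi ball of radius $R/2$. Since $|\tau_\zeta(0)|=|\tau(\zeta)|$, the scaling property gives
$$
 \Bigl|\sum_{d(x,y)<Rr}\chi_x(y_x)-1\Bigr|\le KR^{-S}+o(1). \eqno(7)
$$

{\em The maps $g_x$.} The function $\tau/\tau_\zeta$ is affine in $Y$ and has no zero on the closed unit ball. By compactness, for $\zeta\in V_x$ its modulus lies between $1/C$ and $C$ on the ball of radius $1+1/C$. So a Taylor polynomial $h_\zeta(Y)$ of $(\tau_\zeta/\tau)^{\mu+S}$, of degree $CS$, approximates its squared modulus on the sphere with relative error at most $\epsilon/20$. The function
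$$
 |\tau/\tilde\tau|^{2S}\,\tilde b_x\cdot\frac1{I_0}\int_{V_x}|h_\zeta|^2\,d\zeta
$$
is a sum of squares of degree $CS$, bounded by $K$. By lemma 2.2(b) it equals $|\Phi_x(Y)|^2$, where $\Phi_x$ has at most $CS^m$ components. By Cauchy's estimates $\Phi_x$ has size at most $K$. Put
$$
 g_x'=\tau^\mu\,\tilde\tau^S\,\Phi_x(Y),\qquad
 g_x''=\delta\,\tau^{\mu+S}(z^\gamma)_{|\gamma|<S},
$$
where $0<\delta\le1$. On $\Sigma$ the function $|g_x'|^2$ equals $\chi_x\tilde b_x$ up to a relative error $\epsilon/20$.

Now substitute $Z_{x,r}$ for $(z,w)$, and let $g_x=(g_x',g_x'')$. Lemma 2.1(a) gives $\|g_x\|_{x,r,-2\mu}\le K$. For the factor $\tilde\tau^S$, which becomes $\tau(Z_{x,\rho})^S$, we use here that $\|\cdot\|_r\le\|\cdot\|_\rho$. By (3) we can fix $\delta=1/K$ so that $\sum_x|g_x''|^2\le\epsilon/10$ on $M$. Also by (3),
$$
 \sum_x|g_x|_{y,r}\le K,\qquad \sum_{d(x,y)\ge Rr}|g_x|_{y,r}\le KR^{-S}. \eqno(8)
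$$
Colour $X_r$ with $CR^{2n}$ colours so that, for each $y$, the points $x$ with $d(x,y)<Rr$ have different colours. Give each colour its own group of coordinates in $\C^L$, and place $g_x$ in the group of its colour. Then (i) holds. From (6), (7), (8) and the scaling property,
$$
 \bigl||g|^2-b\bigr|\le\epsilon/5+KR^{-S}+K(R\Lambda^{-1/2})^S+o(1).
$$
This gives (ii) for large $R$ and $\Lambda_0$.

{\em Division.} Given $y$, choose $x\in X_r$ with $d(x,y)\le2r$. The $2n-1$ functions $Z_{y,r}$ and $(\bar z_x-\bar z_x(y))/r$ are complex formal coordinates on $M$ at $y$. In the scaling limit they are $z,w,\overline{Uz}$ on $\Sigma$, where $\Re w=w-i|z|^2$. Hence passing to these coordinates multiplies sizes of Taylor polynomials of degree $<S$ by at most $K$. Expand $\delta^{-1}\overline{\tau(Z_{x,r})}^{\,-\mu-S}f$ in them, collect the powers of $\bar z_x/r$, and drop the monomials in $Z_{y,r}$ of weight $\ge S$. This gives a row $B(f)$ such that $f-B(f)\bar g_x''$ vanishes to weight $S$ at $y$. We regard $B$ as a linear map, of norm at most $K$, on the space of Taylor polynomials of weight $<S$.

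In the coordinates occupied by $g_x''$ we have $|\Psi-\bar g_x''|_{y,r}\le KR^{-S}+1/K_0$, by (8). If $R$ and $K_0$ are large, the operator $f\mapsto B(f)\Psi$ on that space is within $\frac12$ of the identity. Inverting it proves (iii).
\end{proof}

\subsection*{Amplitudes and blocks}
Given $\Lambda$, put
$$
 \beta=2k+\tfrac12,\qquad S=\lceil6n\beta\log\Lambda\rceil,\qquad r_q=\Lambda^{-q-1}r_*.
$$
Thus $12\beta\le S$ and $\Lambda^{3\beta}\le2^S$. At step $q=0,1,\ldots$ we shall add a map from lemma 2.3 at scale $r_q$, with an amplitude $\alpha_q$, in one of finitely many blocks $\C^L$ of coordinates. We arrange that whatever is already in that block is dominated by a few pivots.

Let $T_\ell$ be the least power of two which is $\ge S$. For $i=\ell,\ldots,2$ let $T_{i-1}$ be the least power of two which is $\ge\max(4,\log T_i)$, and let $T_0=1$. Each $T_{i-1}$ divides $T_i$. For $1\le i\le\ell$ let $h_i$ be the continuous $T_i$-periodic function with
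$$
 h_i(t)=\kappa_i\,t\log(T_i/t)\quad(0<t\le T_i),\qquad
 \kappa_i=\frac{\beta}{2\ell\log T_i}.
$$
It is nonnegative and concave on each period, and it changes by at most $\beta/2\ell$ between consecutive integers. Put $h=\sum h_i$ and $\alpha_q=\Lambda^{-\beta q-h(q)}$. Then
$$
 \alpha_0=1,\qquad \alpha_q\le\Lambda^{-\beta q},\qquad
 \Lambda^{\beta/2}\le\alpha_q/\alpha_{q+1}\le\Lambda^{3\beta/2}. \eqno(9)
$$

Let $\kappa_{\ell+1}=1$ and $J_i=1+\lceil S/(\kappa_iT_{i-1})\rceil$ for $1\le i\le\ell+1$. Write $q=\sum_{i=1}^{\ell+1}d_iT_{i-1}$, with digits $0\le d_i<T_i/T_{i-1}$ for $i\le\ell$. The $i$-th {\it slot\/} of $q$ is $d_i$ if $d_i<J_i$, and $J_i+(d_i\bmod J_i)$ otherwise. A slot is $0$ only if the digit is $0$. We take one block $\C^L$ for each possible sequence of slots, and assign to $q$ the block of its sequence. The total dimension is $N=L\prod2J_i$. Once $\Lambda$ is fixed in terms of $n$ and $\ell$, we have $S\le Ck$, $J_i\le C$ for $i\ge2$, and $J_1\le C\log T_1\le C\log^{[\ell]}k$. This gives (1).

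The {\it anchors\/} of $q$ are the numbers $q_i$, $0\le i\le\ell+1$, obtained by replacing the first $i$ digits of $q$ by zeros. Thus $q_0=q$ and $q_{\ell+1}=0$, and distinct anchors have distinct blocks. For $0\le p<q$ there is a unique $i$ with $q_i\le p<q_{i-1}$. It is the position of the highest digit in which $p$ and $q$ differ. We say that $p$ {\it collides\/} with $q$ if their $i$-th slots agree. This happens in each of the following cases.

(A) Some anchor $p_l$ of $p$ has the block of $q$. Then the first $l$ digits of $q$ vanish, so $i>l$ and the $i$-th slots agree.

(B) $p$ has the block of an anchor $q_l\ne p$. Then the first $l$ digits of $p$ vanish, and again $i>l$.

Define $e_j(p,s)=h(p)-h(s)+(j-\beta)(s-p)$, so that
$$
 \alpha_p(r_s/r_p)^j=\alpha_s\Lambda^{-e_j(p,s)}. \eqno(10)
$$
By (9), $e_S(p,q)\ge S(q-p)/2$ for $p<q$.

\begin{lemma}
Fix $q$. For $0\le p<q$ and $0\le j\le S$ there are anchors $s(p,j)$ of $q$, with $s(p,S)=q$, such that $\sum_{p,j}\Lambda^{-e_j(p,s(p,j))}\le K$. The part of this sum in which $p$ collides with $q$ is at most $K\Lambda^{-S/2}$.
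\end{lemma}

\begin{proof}
The terms with $j=S$ add up to at most $2\Lambda^{-S/2}$. Let $j<S$ and $q_i\le p<q_{i-1}$, and put $\Delta=\min(p-q_i,\,q_{i-1}-p)$. We claim that $e_j(p,s)\ge\kappa_i\Delta/2$ for $s=q_i$ or for $s=q_{i-1}$. If $p=q_i$, take $s=p$. If $i=\ell+1$, then $h$ vanishes at both anchors, and the claim follows from $|j-\beta|\ge\frac12$.

In the remaining case the $h_l$ with $l<i$ vanish at both anchors, and those with $l\ge i$ are concave between them. So for both anchors
$$
 e_j(p,s)\ge h_i(p)-h_i(s)+\theta\,(s-p),\qquad \theta=j-\beta-\sum_{l>i}h_l'(p).
$$
We have $h_i(q_i)=0$ and $h_i(p)=(h_i'(p)+\kappa_i)(p-q_i)$. If $\theta\le h_i'(p)+\kappa_i/2$, the claim holds with $s=q_i$. Otherwise it holds with $s=q_{i-1}$, by concavity of $h_i$.

If $p$ collides with $q$, their $i$-th digits are at least $J_i$ and differ by at least $J_i$. Then $\Delta\ge(J_i-1)T_{i-1}$, so $\kappa_i\Delta\ge S$. Fewer than $T_\ell\le2S$ values of $p$ have $i\le\ell$, and for $i=\ell+1$ each value of $\Delta$ occurs at most twice. Both estimates follow by summation.
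\end{proof}

\subsection*{The induction}
We construct maps $G_q=\alpha_q(g^q+H_q)$ into $\C^N$, holomorphic near $\overline D$. Here $g^q$ is a map from lemma 2.3 at scale $r_q$, placed in the block of $q$, and $H_q$ takes values in the blocks of the other anchors of $q$. Put $F_{-1}=0$, $F_q=F_{q-1}+G_q$ and $E_q=|F_q|^2-|F_{q-1}|^2$. We require on $M$
$$
 \|H_q\|_{r_q}\le\Lambda^{-S/4},\quad
 \|E_q\|_{r_q}\le(K_0^2+1)\alpha_q^2,\quad
 \bigl|(1-\alpha_{q+1}^2)a-|F_q|^2\bigr|\le\epsilon\alpha_q^2. \eqno(11)
$$
Assume this for all indices below $q$. We shall use finitely many inequalities of the form $K\Lambda^{-S/4}\le1$, with $K$ independent of $q$. They hold for all $S$ once $\Lambda\ge\Lambda_0$ is a large constant depending on $n$ and $\ell$. This is how $\Lambda$ is fixed.

{\em Choice of $g^q$.} We apply lemma 2.3 at scale $r_q$ to
$$
 b=\alpha_q^{-2}\bigl((1-\alpha_{q+1}^2)a-|F_{q-1}|^2\bigr),\qquad
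 c_x=(1-\alpha_{q+1}^2/\alpha_q^2)\,a(x).
$$
By (9) and (11), $b$ differs from $(1-\alpha_{q+1}^2/\alpha_q^2)a$ by at most $2^S\epsilon$. The oscillation of $a$ on the cube in (5) is $o(1)$, so the second condition in (5) holds. For the first, use $|F_{q-1}|^2=\sum_{p<q}E_p$ and $\|a\|_{r_{-1}}\le2$. With $\alpha_{-1}=1$, (4), (9) and (11) give
$$
 \|b_{(S)}\|_{x,\rho,S}\le K\sum_{p=-1}^{q-1}\frac{\alpha_p^2}{\alpha_q^2}\Bigl(\frac\rho{r_p}\Bigr)^S
 \le K\sum_{p=-1}^{q-1}\Lambda^{-(S/2-3\beta)(q-p)}\le K\Lambda^{-S/4}\le\epsilon .
$$
The lemma yields $g^q=\sum g_x$. If $q=0$ we take $H_0=0$, and (11) holds. Let $q\ge1$.

{\em Decomposition of $F_{q-1}$.} Let $0=s_1<\cdots<s_\nu=q$ be the anchors of $q$, so $\nu\le\ell+2$. Number their blocks $1,\ldots,\nu$, and let $\Pi$ be the projection to block $\nu$. Let $\Theta$ be the projection of $\bar F_{q-1}$ to the sum of these $\nu$ blocks. By (B), $\Theta$ is a sum of terms of three kinds: the pivots $\alpha_{s_i}\bar g^{s_i}$ with $i<\nu$; terms $\alpha_p\bar g^p$ with $p$ colliding with $q$; and projections of the $\alpha_p\bar H_p$. By (A), only colliding $p$ contribute to $\Pi\Theta$.

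Fix $x\in X_{r_q}$. Split each term of the last two kinds at $x$ as in (4), and assign its $j$-th part to the anchor $s(p,j)$. We obtain
$$
 \Theta=\sum_{i=1}^\nu\alpha_{s_i}f_i,\qquad
 f_i=\bar g^{s_i}+\varphi_i\quad(i<\nu),\qquad f_\nu=\varphi_\nu,
$$
where, by (4), (10), (11) and lemma 2.4,
$$
 \|\varphi_i\|_{x,r_{s_i},S}\le K\Lambda^{-S/4},\qquad
 \|\Pi\varphi_i\|_{x,r_{s_i},S}\le K\Lambda^{-S/2}. \eqno(12)
$$

{\em Elimination.} We construct matrices $U_0=I$ and $U_i=(I-A_i)U_{i-1}$, $1\le i<\nu$, with the following properties. The matrix $A_i$ maps block $i$ into the later blocks and annihilates all other blocks. Its entries are holomorphic polynomials in $Z_{x,r_{s_i}}$ of weighted degree $<S$ and size $\le K\Lambda^{-S/4}$, and those of $\Pi A_i$ have size $\le K\Lambda^{-S/2}$. Finally, the components of $U_if_i$ in the blocks after $i$ vanish to weight $S$ at $x$.

Suppose that $A_1,\ldots,A_{i-1}$ have been found. The size of a polynomial does not increase when it is rewritten at a smaller scale. So by lemma 2.1(a), $U_{i-1}\varphi_i$ satisfies (12) with the exponent $iS$ in place of $S$ in the norms. Since $U_{i-1}$ fixes the vectors of block $i$, we have $U_{i-1}f_i=\bar g^{s_i}+U_{i-1}\varphi_i$. Therefore lemma 2.3(iii) for $g^{s_i}$ applies at the point $x$, with $\Psi$ the $i$-th block of $U_{i-1}f_i$. Dividing each component in the later blocks by $\Psi$ gives the rows of $A_i$.

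Put $U^x=U_{\nu-1}$. For $i<\nu$, lemma 2.1(b) and (10) bound the later blocks of $\alpha_{s_i}U_if_i$, in the norm $\|\cdot\|_{x,r_q,(i+1)S}$, by
$$
 K\alpha_{s_i}(r_q/r_{s_i})^S\le K\Lambda^{-S/2}\alpha_q.
$$
The vector $\Pi U^xf_i=\Pi(I-A_{\nu-1})\cdots(I-A_{i+1})U_if_i$ depends only on those later blocks. For $i=\nu$ we use (12) directly. Since $\nu S\le\mu$, we conclude that
$$
 \|\Pi U^x\Theta\|_{x,r_q,\mu}\le K\Lambda^{-S/2}\alpha_q,\qquad
 \|\Pi(U^x-I)\|_{x,r_q,\mu}\le K\Lambda^{-S/2}. \eqno(13)
$$

{\em Choice of $H_q$.} With $\top$ denoting the transpose, put
$$
 H_q=\sum_{x\in X_{r_q}}(U^x-I)^\top g_x.
$$
This map is holomorphic near $\overline D$ and takes values in the blocks $1,\ldots,\nu-1$. As $g_x$ lies in block $\nu$,
$$
 \langle G_q,F_{q-1}\rangle=\alpha_q\sum_xg_x^\top\,\Pi U^x\Theta .
$$
By (13), (3) and lemma 2.3(i),
$$
 \|H_q\|_{r_q}\le K\Lambda^{-S/2}\le\Lambda^{-S/4},\qquad
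 \|\langle G_q,F_{q-1}\rangle\|_{r_q}\le K\Lambda^{-S/2}\alpha_q^2.
$$
Hence the function
$$
 E_q-\alpha_q^2|g^q|^2=\alpha_q^2|H_q|^2+2\Re\langle G_q,F_{q-1}\rangle
$$
has norm at most $\epsilon\alpha_q^2/2$ at scale $r_q$. Since $(1-\alpha_{q+1}^2)a-|F_q|^2=\alpha_q^2b-E_q$, parts (i) and (ii) of lemma 2.3 give the remaining two inequalities in (11). The induction is complete.

\subsection*{Convergence}
We have $\|G_q\|_{r_q}\le(K_0+1)\alpha_q$ and $k\le S$. By (9),
$$
 \|G_q\|_{\cC^k(M)}=O(\alpha_qr_q^{-2k})=O(\Lambda^{-q/2}).
$$
The vector fields $\partial/\partial Z_j-\varrho_{Z_j}\bigl(\sum_l|\varrho_{Z_l}|^2\bigr)^{-1}\sum_l\varrho_{Z_l}\,\partial/\partial\bar Z_l$ are tangent to $M$ and act on holomorphic functions as $\partial/\partial Z_j$. So all holomorphic derivatives of $G_q$ of order $\le k$ are $O(\Lambda^{-q/2})$ on $M$, and by the maximum principle on $\overline D$. Therefore $G=\sum G_q$ converges in $\cC^k(\overline D)$. By (11), $|G|^2=a$ on $M$. This proves theorem 1.2. \qed

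\section{Remarks and open problems}

\begin{remark}
Forstneri\v c [7] proved that a proper holomorphic map from the ball of $\C^n$, $n\ge2$, to the ball of $\C^N$ is rational if it is of class $\cC^{N-n+1}$ up to the boundary. Huang [9] showed that $\cC^2$ suffices when $N<2n-1$. Nonrational maps continuous up to the boundary exist already for $N=n+1$ (Dor [4]). By corollary 1.5, no finite smoothness independent of $N$ suffices. For $n=2$ and large $N$, the least smoothness which forces rationality lies between $c_\ell N/\log^{[\ell]}N$ and $N-1$.
\end{remark}

\begin{remark}
The proof of theorem 1.3(a) applies at the origin to a divergent series $r$ with algebraically independent coefficients. It therefore also covers the statement of [8] about formal germs.
\end{remark}

\begin{problem}
Can the factor $\log^{[\ell]}k$ be removed from (1)? We have not been able to do so. It is the only gap between theorem 1.2 and theorem 1.3(b) for hypersurfaces, and it enters the proof only through the number of blocks.
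\end{problem}

\begin{problem}
Let $d>1$, and let $r$ be general with some $\xi\cdot\mathcal L$ positive definite. The least $N$ for which $(M_r,0)$ has a $\cC^k$ CR embedding into the sphere of $\C^N$ lies between $ck^m$ and $Ck^{m+d-1}\log^{[\ell]}k$. What is the correct exponent?
\end{problem}

\end{document}
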